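\documentclass{article}
\usepackage{cite}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\QQ}{\mathsf{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}
\title{Exponential Mixing of a Two-Dimensional Compressible Fluid at Low Mach Number}
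\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the barotropic Navier--Stokes system in a square with slip walls, driven by a bounded random force of arbitrary size that is nondegenerate on finitely many divergence-free modes. For every adiabatic exponent $\gamma>1$ and every sufficiently small Mach number, we prove that there is exactly one stationary law in the class of finite-energy weak solutions. This law is carried by regular flows without vacuum. It attracts every weak solution, with arbitrary initial data, at an exponential rate independent of the Mach number, and it gives the almost sure limit of the time averages. The proof treats the fluid as a wave-heat system. The acoustic part is shown to be damped, and a feedback on finitely many parabolic modes makes a regular solution track a given weak solution. We also prove that the stationary laws converge at an algebraic rate in the incompressible limit.
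\end{abstract}

\section{Introduction}

\subsection{Studied problem}

Let $\nu>0$, $\lambda\geq0$ and $\gamma>1$. The object of this paper is the compressible Navier--Stokes system
\begin{subequations}\label{NS}
\begin{align}
&\partial_t\rho+\dv(\rho u)=0,\label{NS1}\\
&\partial_t(\rho u)+\dv(\rho u\otimes u)+\eps^{-2}\nabla p(\rho)=Lu+\rho f,\label{NS2}
\end{align}
in the square $(0,\pi)^2$, with the slip boundary conditions
\begin{equation}\label{NS3}
u\cdot n=0,\qquad \curl u=0 .
\end{equation}
\end{subequations}
Here $Lu=\nu\Delta u+\lambda\nabla\dv u$, the pressure is $p(\rho)=\rho^\gamma/\gamma$, the density $\rho\geq0$ has mean value $1$, and $\eps>0$ is the Mach number. The force is random:
\begin{equation}\label{force}
f(t)=\eta_n(t-n),\qquad t\in[n,n+1),\quad n\in\mathbb N,
\end{equation}
where the $\eta_n$ are independent and identically distributed, bounded and divergence-free.

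The question is whether the statistics of the flow at large times depend on the initial state. For general data, the only solutions known to exist globally are the weak solutions of Lions and Feireisl \cite{Lions,Feireisl}. They may contain vacuum and are not known to be unique. The statistics could therefore also depend on which solution is chosen.

\subsection{State-of-the-art and contribution}

For two-dimensional incompressible flows, uniqueness of the stationary law and exponential mixing are well understood; see \cite{KS,HM,Shi,KNS}. Mixing has recently been proved for several equations without smoothing, such as damped wave and Schr\"odinger equations \cite{LWXZZ,CXZ,LiuLu}. All these equations are globally well posed.

The literature on compressible flows deals mainly with existence. In dimension one, Coti Zelati, Glatt-Holtz and Trivisa \cite{CGT} constructed an invariant measure for a linear pressure and conjectured its uniqueness. Its low Mach number limit is studied in \cite{CCY}, and capillary fluids are treated in \cite{DPS}. In higher dimension, the closest works are those of Breit, Feireisl, Hofmanov\'a and Maslowski \cite{BFHM}, who constructed stationary weak solutions under white noise, and of Breit, Feireisl and Hofmanov\'a \cite{BFH}, who showed that each solution with controlled initial energy generates a stationary one. The validity of the ergodic hypothesis for compressible fluids is discussed in \cite{FFH}. These works leave open whether the stationary regime is unique and whether all solutions converge to it. We know of no earlier answer in dimension greater than one at large Reynolds number, even for smooth solutions.

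We give a positive answer in dimension two for slightly compressible fluids and bounded forces. In informal terms, the result reads as follows.

\begin{theorem}\label{thm:informal}
Fix the viscosities, $\gamma>1$, and an arbitrary bound on the force. Assume that the law of $\eta_n$ has $0$ in its support and is nondegenerate in a sufficiently large finite number of directions. Then, for every small enough $\eps$, system \eqref{NS} has a unique stationary law among finite-energy weak solutions. This law is carried by $H^4$ states without vacuum. The law of every weak solution converges to it exponentially, at a rate independent of $\eps$, and the time averages of every weak solution converge almost surely to the corresponding ensemble averages.
\end{theorem}

Theorem~\ref{thm:main} in Section~\ref{sec:feedback} is the precise version. The threshold on $\eps$ does not depend on the initial data. White noise, dimension three and Mach numbers of order one are not covered.

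The guiding idea comes from the stabilization of a wave-heat cascade by Lhachemi, Prieur and Tr\'elat \cite{LPT}. They first move the hyperbolic spectrum into the left half-plane. They then design the feedback on finitely many parabolic modes only, and a Lyapunov functional shows that the remaining modes do no harm. In \eqref{NS}, sound is the hyperbolic part and vorticity is the parabolic part. We follow the same plan along an arbitrary regular trajectory. No Riesz basis of eigenvectors is available there, so we use Fourier modes for the finite-dimensional model and the relative energy for the remainder. The resulting feedback tracks weak solutions, which lets us dispense with uniqueness and with the Markov property.

Several other ingredients are known. The reduction to finitely many modes goes back to Foias and Prodi \cite{FP}, and the passage from stabilization to mixing follows Kuksin and Shirikyan \cite{KS,Shi}. The relative energy inequality is that of \cite{FJN}; Feireisl and his coauthors have also used it for data assimilation. The cancellation of the acoustic Reynolds stress is due to Lions and Masmoudi \cite{LM}. Lemma~\ref{lem:smooth} is a version, for persistent forces, of the global existence results of \cite{HL,Danchin}. Pressure multipliers were used to obtain absorbing sets and decay in \cite{FeP,PSW}.

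\subsection{Paper organization and technical outline}

Section~\ref{sec:prelim} establishes the damping of the hyperbolic part. The spectral reduction is performed in Section~\ref{sec:reduction}. Section~\ref{sec:feedback} contains the feedback design and the main theorem. The incompressible limit is treated in Section~\ref{sec:limit}, an example is given in Section~\ref{sec:example}, and Section~\ref{sec:conclusion} lists the questions that remain. One computation on weak solutions is justified in the Appendix.

The proof of Theorem~\ref{thm:main} has the following steps:
\begin{itemize}
\item Solutions issued from rest are regular for all times and carry sound waves of size $O(\eps)$ (Lemmas~\ref{lem:smooth} and~\ref{lem:K}).
\item The difference between a weak density and a regular one is damped (Lemma~\ref{lem:J}). In particular, weak solutions have an absorbing set (Lemma~\ref{lem:absorb}).
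\item The low modes of the difference of two solutions obey a finite-dimensional wave-heat model (Lemma~\ref{lem:model}).
\item A Lyapunov functional decays up to terms that involve only the low parabolic modes and the control (Lemma~\ref{lem:lyap}).
\item A feedback that cancels these modes contracts the relative energy (Theorem~\ref{thm:stab}).
\item The feedback is hidden in the noise by a coupling argument.
\end{itemize}

\section{Preliminary damping and a priori properties}\label{sec:prelim}

\subsection{Functional setting}

By reflection across the walls, we work on $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$. Scalar functions are even in each variable. The $i$-th component of a vector field is odd in $x_i$ and even in the other variable, so vector fields have zero mean. This encodes \eqref{NS3}.

Integrals without bounds are taken over $\mathbb T^2$ with the normalized measure. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2$, and $\|\cdot\|_j$ and $\langle\cdot,\cdot\rangle_j$ for those of $H^j$. The operator $\Delta^{-1}$ acts on the mean-free part of a function, $\QQ=\nabla\Delta^{-1}\dv$ and $\PP=I-\QQ$. Our convention is $\dv(z\otimes u)=\sum_j\partial_j(u_jz)$. The dissipation $D(w)=\nu\|\nabla w\|^2+\lambda\|\dv w\|^2$ satisfies
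\begin{equation}\label{sobolev}
\|w\|_{L^s}\leq C_sD(w)^{1/2},\qquad s<\infty .
\end{equation}

We fix an arbitrary $B>0$. The force $f$ is always divergence-free with $\|f(t)\|_3\leq B$. A divergence-free force $g$ with $\|g(t)\|_3\leq B+1$ is called \emph{admissible}. Unless stated otherwise, the positive constants $c,C$ depend only on $\nu,\lambda,\gamma,B$. No constant depends on $\eps\in(0,1]$.

Let $H=p/(\gamma-1)$ and $H(\rho|r)=H(\rho)-H(r)-H'(r)(\rho-r)$. The energy of a state with momentum $m$ is
\[
\cE(\rho,m)=\int\Big(\frac{|m|^2}{2\rho}+\eps^{-2}H(\rho|1)\Big).
\]

\begin{definition}\label{def:weak}
A \emph{weak solution} consists of $\rho\geq0$ with $\int\rho=1$, a velocity $u\in L^2_{\rm loc}([0,\infty);H^1)$ and a function $E:[0,\infty)\to[0,\infty)$ such that:
\begin{itemize}
\item $\rho\in C([0,\infty);L^1)$, and $m=\rho u$ is weakly continuous in $L^{2\gamma/(\gamma+1)}$;
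\item \eqref{NS1} and \eqref{NS2} hold in the sense of distributions, and so does
\[
\partial_t\phi(\rho)+\dv(\phi(\rho)u)+(\rho\phi'(\rho)-\phi(\rho))\dv u=0
\]
for every $\phi\in C^1([0,\infty))$ that is constant near infinity;
\item $E(t)\geq\cE(\rho(t),m(t))$ for all $t$, with equality for almost all $t$, and
\begin{equation}\label{energy}
E(t)+\int_s^tD(u)\leq E(s)+\int_s^t\!\!\int\rho f\cdot u,\qquad 0\leq s\leq t .
\end{equation}
\end{itemize}
\end{definition}

\begin{remark}
The renormalized finite-energy solutions of \cite{Lions,Feireisl}, with the energy inequality in differential form, fit this definition: for $t>0$, take for $E(t)$ the essential left limit of the energy. Below, a differential inequality always means its integrated form between any two times, as in \eqref{energy}. A function that satisfies such an inequality has no upward jump, so Gr\"onwall's lemma and continuity arguments apply to it.
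\end{remark}

\subsection{Damping of sound and regular solutions}

Let $(r,U)$ be a regular solution with force $g$. Set $\kappa=(\gamma-1)/2$, define $a$ by $r^\kappa=1+\kappa\eps a$, and let $V=\PP U$ and $Q=\QQ U$. The system becomes
\begin{subequations}\label{sym}
\begin{align}
&\partial_ta+U\cdot\nabla a+(\eps^{-1}+\kappa a)\dv U=0,\\
&\partial_tU+U\cdot\nabla U+(\eps^{-1}+\kappa a)\nabla a=r^{-1}LU+g.\label{sym2}
\end{align}
\end{subequations}
The pair $(a,Q)$ is the acoustic part. If $q$ is a gradient, then so is $q\cdot\nabla q$. Since $\dv V=0$, an integration by parts gives
\begin{equation}\label{LMid}
-\int(q\cdot\nabla V)\cdot q=\int(\dv q)\,V\cdot q .
\end{equation}

\begin{lemma}\label{lem:smooth}
There exist $K,\eps_1>0$ such that, for $\eps\leq\eps_1$ and every admissible $g$, the solution issued from $(r,U)=(1,0)$ is global and satisfies, at all times,
\begin{equation}\label{refbounds}
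\|(a,U)\|_4\leq K,\qquad \|(a,Q)\|\leq K\eps .
\end{equation}
\end{lemma}

\begin{proof}
By the classical local theory \cite{VH,MN}, there is a unique maximal solution, continuous in $H^4$, with $U$ locally square integrable in $H^5$. It continues as long as its $H^4$ norm is bounded and $r$ stays away from $0$. Let $K$ be a constant to be chosen, and consider an interval $[0,T)$ on which
\begin{equation}\label{boot}
\|(a,U)\|_4\leq K,\qquad\|(a,Q)\|\leq\eps^{1/2}.
\end{equation}
It suffices to improve both bounds. In this proof, $O(\cdot)$ and $o(1)$ refer to $\eps\to0$ with $K$ fixed, uniformly in time, whereas $c,C$ are independent of $K$. By interpolation, $\|(a,Q)\|_3=o(1)$. From $\int r=1$ we get $\int a=O(\eps)$. Applying $\PP$ to \eqref{sym2} gives $\|\partial_tV\|_2=O(1)$.

\emph{Step 1: the acoustic part.} Let $\pi_V=-\Delta^{-1}\dv(V\cdot\nabla V)$, $\tilde a=a-\eps\pi_V$ and $y=\|(\tilde a,Q)\|$. With $\nu_1=\nu+\lambda$, we have
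\begin{align*}
\partial_t\tilde a+\eps^{-1}\dv Q&=-V\cdot\nabla\tilde a+F_1,\\
\partial_tQ+\eps^{-1}\nabla\tilde a&=\nu_1\Delta Q-\QQ(V\cdot\nabla Q+Q\cdot\nabla V)+F_2,
\end{align*}
where
\begin{align*}
F_1&=-Q\cdot\nabla a-\kappa a\dv Q-\eps(\partial_t\pi_V+V\cdot\nabla\pi_V),\\
F_2&=-Q\cdot\nabla Q-\kappa a\nabla a+\QQ\big((r^{-1}-1)LU\big).
\end{align*}
Both terms have $L^2$ norm at most $o(1)y+O(\eps)$. By \eqref{LMid},
\[
\tfrac12(y^2)'+\nu_1\|\nabla Q\|^2=\int(\dv Q)\,V\cdot Q+o(1)y^2+O(\eps y).
\]
Moreover, $\eps\partial_t\tilde a=-\dv Q+O(\eps)$ and $\eps\partial_tQ=-\nabla\tilde a+O(\eps)$ in $L^2$. Using $\int\tilde a\,V\cdot\nabla\tilde a=0$ and $\int\tilde a=O(\eps)$, we obtain
\begin{align*}
\Big(\eps\int\tilde a\,V\cdot Q\Big)'&=-\int(\dv Q)\,V\cdot Q+O(\eps y),\\
\big(-\eps\langle Q,\nabla\Delta^{-1}\tilde a\rangle\big)'&=\|Q\|^2-\|\tilde a\|^2+O(\eps y+\eps^2).
\end{align*}
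Set $Z=\frac12y^2+\eps\int\tilde a\,V\cdot Q-\frac{\nu_1}{2}\eps\langle Q,\nabla\Delta^{-1}\tilde a\rangle$. Then $Z=(\frac12+o(1))y^2$. Since $\|Q\|\leq\|\nabla Q\|$, we have $Z'+\frac{\nu_1}{4}y^2\leq O(\eps^2)$. As $Z(0)=0$, it follows that $\|(a,Q)\|=O(\eps)$.

\emph{Step 2: the vorticity.} The function $\omega=\curl U$ solves
\[
\partial_t\omega+\dv(\omega U)=\nu\Delta\omega+\curl\big(g+(r^{-1}-1)LU\big).
\]
Since $\|\dv U\|_{L^\infty}=o(1)$, we get $\frac12(\|\omega\|^2)'+\nu\|\nabla\omega\|^2\leq C\|\omega\|+o(1)$. Hence $\|\omega\|\leq C$, and therefore $\|U\|_1\leq C$.

\emph{Step 3: the top order.} Let $X=\|(a,U)\|_4$. The first-order part of \eqref{sym} is symmetric, and its terms in $\eps^{-1}$ have constant coefficients. The usual commutator estimate gives
\[
(X^2)'+c\|U\|_5^2\leq C\|\nabla(a,U)\|_{L^\infty}X^2+C\|U\|_5+O(\eps)\|U\|_5^2 .
\]
By Step 2 and interpolation, $\|\nabla U\|_{L^\infty}\leq C\|U\|_5^{1/4}$ and $\|U\|_4^2\leq C\|U\|_5^{3/2}$. The product is subquadratic in $\|U\|_5$. Also $\|\nabla a\|_{L^\infty}=o(1)$. Thus, for a constant $C_K$ depending on $K$,
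\[
(X^2)'+c\|U\|_5^2\leq C+C_K\|a\|_4^2 .
\]
Next, $I=\eps\langle U,\nabla a\rangle_3$ is $O(\eps)$, and \eqref{sym} gives
\[
I'\leq-\|\nabla a\|_3^2+\|\dv Q\|_3^2+O(\eps)(1+\|U\|_5)\leq-c\|a\|_4^2+o(1)(1+\|U\|_5^2),
\]
where we used $\|Q\|_4^2\leq C\|Q\|^{2/5}\|U\|_5^{8/5}$. For $A$ large in terms of $K$, and then $\eps$ small, we deduce $(X^2+AI)'+c(X^2+AI)\leq C$. Therefore $X\leq C_0$, with $C_0$ independent of $K$.

With $K=2C_0$ and $\eps$ small, both bounds in \eqref{boot} are improved. Enlarging $K$ according to Step 1 gives \eqref{refbounds}.
\end{proof}

We call \emph{reference solution} any solution $(r,U)$, continuous in $H^3$, with $\int r=1$ and an admissible force $g$, that satisfies \eqref{refbounds}. Set $G=\partial_tU+U\cdot\nabla U-g$. Interpolation gives $\|(a,Q)\|_3\leq C\eps^{1/4}$. After decreasing $\eps_1$, we infer from \eqref{sym2} that $\frac12\leq r\leq2$ and
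\begin{subequations}\label{ref}
\begin{align}
&\|U\|_{W^{2,\infty}}+\|V\|_{W^{1,\infty}}+\|\partial_tV\|_{L^\infty}+\eps^{-1}\|r-1\|_{W^{1,\infty}}\leq C,\\
&\|Q\|_{W^{1,\infty}}+\eps\|\partial_tU\|_{L^\infty}+\eps\|G\|_{L^\infty}\leq C\eps^{1/4}.
\end{align}
\end{subequations}
From now on $\eps\leq\eps_1$, and $\eps_1$ may be decreased finitely many times.

\subsection{Relative energy}

Consider a weak solution with force $f$ and a reference solution with force $g=f+h$. We set
\[
\delta=\rho-r,\quad w=u-U,\quad z=m-\rho U=\rho w,\quad D=D(w),
\]
\[
\cP=\eps^{-2}\int H(\rho|r),\qquad \cR=E-\cE(\rho,m)+\int\frac{|z|^2}{2\rho}+\cP .
\]
Subtracting the equations gives
\begin{subequations}\label{diff}
\begin{align}
&\partial_t\delta+\dv z+\dv(\delta U)=0,\label{diff1}\\
&\partial_tz+\dv(z\otimes u)+z\cdot\nabla U+\eps^{-2}\nabla\big(p(\rho)-p(r)\big)=Lw-\rho h-\delta G.\label{diff2}
\end{align}
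\end{subequations}
Testing \eqref{NS2} with $U$ and \eqref{NS1} with $\frac12|U|^2-\eps^{-2}H'(r)$, and combining with \eqref{energy}, one obtains the relative energy inequality \cite{FJN}:
\begin{equation}\label{REI}
\cR'+D\leq-\int\rho\,(w\cdot\nabla U)\cdot w-\frac{\gamma-1}{\eps^2}\int H(\rho|r)\dv U-\int\frac{\delta}{r}LU\cdot w-\int z\cdot h .
\end{equation}
The quantity $H(\rho|r)$ is comparable to $\delta^2$ for $\rho\leq4$ and to $\rho^\gamma$ for $\rho\geq4$. Hence, with $\gamma_0=\min(\gamma,2)$,
\begin{equation}\label{delta}
\cR\leq1\quad\Longrightarrow\quad\|\delta\|_{L^{\gamma_0}}\leq C\eps\cR^{1/2},\quad\|\rho-1\|_{L^{\gamma_0}}\leq C\eps,\quad\|\rho\|_{L^\gamma}\leq C.
\end{equation}
We will also use the identity
\begin{equation}\label{pressure}
p(\rho)-p(r)=\delta+(p'(r)-1)\delta+(\gamma-1)H(\rho|r).
\end{equation}
When $\cR\leq1$, its last two terms are bounded in $L^1$ by $C\eps^2\cR^{1/2}$. By \eqref{sobolev}, \eqref{ref} and \eqref{delta}, as long as $\cR\leq1$ we have
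\begin{equation}\label{crude}
\cR'+\tfrac12D\leq C\cR-\int z\cdot h .
\end{equation}
In particular, the two solutions coincide if $h=0$ and $\cR(0)=0$. This weak-strong uniqueness holds for any admissible force.

\begin{lemma}\label{lem:K}
Let $\cK_\eps$ be the closure in $H^3$ of the set of all values taken by the solutions of Lemma~\ref{lem:smooth}. This set is compact. For $Y\in\cK_\eps$ and admissible $g$, there is a unique reference solution issued from $Y$, and it stays in $\cK_\eps$. Its value $S(Y,g)$ at time $1$ depends continuously on $Y$ and on $g\in L^2(0,1;L^2)$.
\end{lemma}

\begin{proof}
Compactness follows from \eqref{refbounds}. If $Y$ is reached from rest, existence follows from Lemma~\ref{lem:smooth} by concatenating the forces. For fixed $\eps$, reference solutions are bounded in $H^4$ and uniformly Lipschitz in time with values in $H^2$. They thus form a relatively compact subset of $C([0,T];H^3)$ for every $T$. Passing to the limit gives existence for all $Y\in\cK_\eps$. Uniqueness follows from \eqref{crude}, and continuity follows from compactness and uniqueness.
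\end{proof}

\subsection{Damping of the density}

The left-hand side of \eqref{REI} does not control $\cP$. To recover this term, we introduce
\[
\sigma=\frac{\rho-r}{\rho+r}\in[-1,1],\qquad\psi=\nabla\Delta^{-1}\sigma,\qquad\cJ=-\int z\cdot\psi .
\]
The boundedness of $\sigma$ is what allows every $\gamma>1$.

\begin{lemma}\label{lem:J}
We have $|\cJ|\leq C\eps\cR$. On any time interval where $(r,U)\equiv(1,0)$, and on any time interval where $\cR\leq1$,
\begin{equation}\label{Jineq}
\cJ'+c\cR\leq C\|\rho\|_{L^\gamma}D+C\eps\|h\|_{L^\infty}\cR^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Separating the cases $\rho\leq4$ and $\rho\geq4$, one checks that
\[
\sigma^2\leq CH(\rho|r),\qquad (p(\rho)-p(r))\sigma\geq cH(\rho|r).
\]
Thus $\|\sigma\|+\|\psi\|_{L^s}\leq C_s\eps\cP^{1/2}$ and $\|\psi\|_{L^\infty}+\|\nabla\psi\|_{L^s}\leq C_s$ for $s<\infty$. It follows that
\begin{equation}\label{rhopsi}
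\int\rho|\psi|^2\leq C\eps^2\cP .
\end{equation}
Indeed, one uses the $L^\infty$ bound on $\psi$ if $\eps^2\cP\geq1$, and $\|\rho\|_{L^\gamma}\leq C$ otherwise. The bound on $\cJ$ follows by the Cauchy--Schwarz inequality.

Testing \eqref{diff2} with $\psi$ (see the Appendix) gives, with $\bar\sigma=\int\sigma$,
\begin{multline}\label{Jid}
\cJ'+\eps^{-2}\int(p(\rho)-p(r))(\sigma-\bar\sigma)\\
=-\int z\cdot(\Psi_1+\Psi_2)+\int(z\cdot\nabla U+\rho h+\delta G)\cdot\psi+(\nu+\lambda)\int\sigma\dv w,
\end{multline}
where
\begin{align*}
\Psi_1&=w\cdot\nabla\psi-\QQ(\sigma w)+\nabla\Delta^{-1}\Big(\sigma\dv w-\frac{1-\sigma^2}{2r}\dv(rw)\Big),\\
\Psi_2&=U\cdot\nabla\psi-\QQ(\sigma U)+\nabla\Delta^{-1}(\sigma\dv U).
\end{align*}
For $2\leq s<\infty$, we have $\|\Psi_1\|_{L^s}\leq C_sD^{1/2}$ and $\|\Psi_2\|_{L^s}\leq C_s\|\sigma\|_{L^s}$. By \eqref{sobolev} and \eqref{rhopsi},
\begin{gather*}
\int\rho|w|^2+\Big|\int z\cdot\Psi_1\Big|\leq C\|\rho\|_{L^\gamma}D,\\
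\Big|\int\rho h\cdot\psi\Big|\leq C\eps\|h\|_{L^\infty}\cR^{1/2},\qquad\Big|\int\sigma\dv w\Big|\leq C\eps(\cR D)^{1/2}.
\end{gather*}

Assume that $(r,U)\equiv(1,0)$. Then $\Psi_2$ and $G$ vanish. Since $\sigma$ is concave in $\rho$ and $p$ is convex, Jensen's inequality gives $\bar\sigma\leq0\leq\int(p(\rho)-p(1))$. The pressure term in \eqref{Jid} is therefore at least $c\cP$.

Assume instead that $\cR\leq1$. By \eqref{pressure} and $\int\delta=0$, the pressure term is at least $c\cP-C\eps\cR$. Writing $z=rw+\delta w$ and taking $s=2\gamma_0/(\gamma_0-1)$, we get
\[
\Big|\int z\cdot\Psi_2\Big|\leq2\|w\|\,\|\Psi_2\|+\|\delta\|_{L^{\gamma_0}}\|w\|_{L^s}\|\Psi_2\|_{L^s}\leq C\eps(\cR D)^{1/2}.
\]
By \eqref{ref}, \eqref{delta} and \eqref{rhopsi}, we also have $|\int(z\cdot\nabla U+\delta G)\cdot\psi|\leq C\eps\cR$.

In both cases \eqref{Jineq} follows for small $\eps$, because $\|\rho\|_{L^\gamma}\geq1$ and $\cR=\frac12\int\rho|w|^2+\cP$ at almost every time.
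\end{proof}

\begin{lemma}\label{lem:absorb}
There exists $R_0\geq1$, independent of $\eps$ and larger than the energy of every state in $\cK_\eps$, such that every weak solution satisfies $E(t)\leq R_0$ for $t\geq C(1+E(0))^{1/\gamma}$. Moreover, if $E\leq R_0$ on $[s,t]$, then
\begin{equation}\label{smallforce}
E(t)\leq Ce^{-c(t-s)}+C\int_s^t\|f\|_{L^\infty}^2 .
\end{equation}
\end{lemma}

\begin{proof}
Take the state of rest as reference solution, so that $\cR=E$ and $h=-f$. Since $\int\rho=1$, interpolation provides $\gamma_1\in(1,\gamma)$ with $\|\rho\|_{L^{\gamma_1}}^2\leq\|\rho\|_{L^\gamma}^{(\gamma-1)/2}$. Hence \eqref{energy} and \eqref{sobolev} give
\[
E'+\tfrac12D\leq C\|\rho\|_{L^\gamma}^{(\gamma-1)/2}\|f\|_{L^\infty}^2 .
\]
Let $R\geq1$. As long as $E\leq4R$, we have $\|\rho\|_{L^\gamma}\leq\Lambda:=CR^{1/\gamma}$. For a small constant $c'$, the function $Z=E+c'\Lambda^{-1}\cJ$ lies between $\frac34E$ and $\frac54E$. By Lemma~\ref{lem:J}, it satisfies $Z'+c\Lambda^{-1}Z\leq C\Lambda^{(\gamma-1)/2}\|f\|_{L^\infty}^2$. Therefore
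\begin{equation}\label{Edecay}
E(t)\leq2e^{-c(t-s)/\Lambda}E(s)+C\Lambda^{(\gamma-1)/2}\int_s^te^{-c(t-\tau)/\Lambda}\|f(\tau)\|_{L^\infty}^2\,\mathrm d\tau .
\end{equation}
The last term is at most $CR^{(\gamma+1)/(2\gamma)}$. As $\gamma>1$, it is at most $R/4$ when $R\geq R_0$ and $R_0$ is large. Consequently, $E(s)\leq R$ implies $E(t)\leq3R$ for all $t\geq s$, and $E(t)\leq R/2$ for all $t\geq s+CR^{1/\gamma}$. Applying this to $R=2^jR_0,\dots,2R_0$ proves the first claim. The second one is \eqref{Edecay} with $R=R_0$.
\end{proof}

\section{Spectral reduction}\label{sec:reduction}

\subsection{Finite-dimensional model}

Let $N\geq2$, and let $\Pi$ be the projection onto the Fourier modes $|k|\leq N$. We define
\[
b=\Pi\PP z,\qquad q=\Pi\QQ z,\qquad d=\eps^{-1}\Pi\delta,\qquad\zeta=w-b-q .
\]
Thus $b$ collects the low parabolic modes, $(d,q)$ collects the low hyperbolic modes, and $\zeta$ is the residue. We also set
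\[
\cB\varphi=\Pi\PP\big(\dv(\varphi\otimes U)+\varphi\cdot\nabla U\big),\qquad\Sigma=\cR+D .
\]
Constants denoted by $C_N$, and those implied in $O_N(\cdot)$, may depend on $N$. The constants $c,C$ do not. Throughout this section, we work on a time interval on which $\cR\leq1$ and $h=\Pi\PP h$.

\begin{lemma}\label{lem:model}
If $\eps$ is small enough in terms of $N$, then
\begin{equation}\label{modes}
\|b\|,\ \|q\|\leq2\cR^{1/2},\qquad\|d\|\leq C_N\cR^{1/2},\qquad\|\zeta\|\leq CN^{-1}D^{1/2}.
\end{equation}
The bounds on $b,q,d$ hold at every time. These three functions are absolutely continuous, and
\begin{subequations}\label{model}
\begin{align}
&\eps d'+\dv q=O_N(\eps\cR^{1/2}),\label{model1}\\
&\eps q'+\nabla d=O_N(\eps\Sigma^{1/2}+\eps\|h\|),\label{model2}\\
&b'=\nu\Delta b-\cB(b+q+\zeta)-h+O_N(\eps^{1/4}\Sigma^{1/2}+\cR+\eps\|h\|).\label{model3}
\end{align}
\end{subequations}
\end{lemma}

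\begin{remark}
To leading order, \eqref{model} is a wave-heat cascade: the wave equation \eqref{model1}--\eqref{model2} is closed, and it enters the parabolic equation through the source $\cB q$. In contrast with \cite{LPT}, the control acts on the parabolic equation.
\end{remark}

\begin{proof}
The operator $\Pi$ maps $L^1$ into every Sobolev space, with norm $C_N$. Hence \eqref{delta} gives the bound on $d$, as well as
\[
\|\Pi z\|^2=\int z\cdot\Pi z\leq(2\cR)^{1/2}\Big(\int\rho|\Pi z|^2\Big)^{1/2}\leq(2\cR)^{1/2}(1+C_N\eps)\|\Pi z\| .
\]
This bounds $b$ and $q$. By \eqref{sobolev} and \eqref{delta},
\begin{equation}\label{zw}
\|z-w\|_{L^1}\leq C\eps D^{1/2}.
\end{equation}
Since $\zeta=(I-\Pi)w+\Pi(w-z)$, we get $\|\zeta\|\leq(CN^{-1}+C_N\eps)D^{1/2}$.

Equation \eqref{model1} is the projection of \eqref{diff1}. In \eqref{diff2}, we have
\[
\|z\|_{L^1}\leq C\cR^{1/2},\qquad\|z\otimes w\|_{L^1}\leq C\cR,\qquad\|\delta G\|_{L^1}\leq C\eps^{1/4}\cR^{1/2}.
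\]
Applying $\eps\Pi\QQ$ and using \eqref{pressure} gives \eqref{model2}. Applying $\Pi\PP$ removes the pressure. By \eqref{zw}, we may replace $\cB z$ by $\cB w$ and $\Pi\PP Lw$ by $\nu\Delta b$, with an error $O_N(\eps D^{1/2})$. Finally, $\Pi\PP(\rho h)=h+O_N(\eps\|h\|)$. This gives \eqref{model3}.
\end{proof}

\subsection{Lyapunov functional}

\begin{lemma}\label{lem:lyap}
There exist $c_0,c_1\in(0,1]$, independent of $N$, with the following property. If $N$ is large enough and $\eps$ is small enough in terms of $N$, then
\[
\cL=\cR+\eps\int d\;V\cdot q+c_0\cJ
\]
satisfies $|\cL-\cR|\leq C_N\eps\cR$ and
\begin{equation}\label{lyap}
\cL'+c_1\cL\leq C\|b\|^2-\langle b,h\rangle+C_N\eps\cR^{1/2}\|h\| .
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from Lemmas~\ref{lem:J} and~\ref{lem:model}. Consider the right-hand side of \eqref{REI}. Its last term is $-\langle b,h\rangle$. By \eqref{sobolev}, \eqref{ref} and \eqref{delta}, its second and third terms are at most $C\eps^{1/4}\Sigma$. At the same cost, we may replace $\rho$ by $1$ and $U$ by $V$ in the first term. We then insert $w=b+q+\zeta$. Since $b$ and $q$ are orthogonal, both have norm at most $\|w-\zeta\|\leq CD^{1/2}$. Using \eqref{LMid} and \eqref{modes}, we find
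\[
\cR'+D\leq\int(\dv q)\,V\cdot q+C\|b\|D^{1/2}+C(N^{-1}+\eps^{1/4})\Sigma-\langle b,h\rangle .
\]
By \eqref{model1}, \eqref{model2} and $\int d\;V\cdot\nabla d=0$,
\[
\Big(\eps\int d\;V\cdot q\Big)'=-\int(\dv q)\,V\cdot q+O_N\big(\eps\Sigma+\eps\cR^{1/2}\|h\|\big).
\]
By Lemma~\ref{lem:J}, $\cJ'+c\cR\leq CD+C_N\eps\cR^{1/2}\|h\|$. We add the three relations, the last one with a small weight $c_0$, and apply Young's inequality. This yields
\[
\cL'+c\Sigma\leq C\|b\|^2-\langle b,h\rangle+(CN^{-1}+C_N\eps^{1/4})\Sigma+C_N\eps\cR^{1/2}\|h\| .
\]
Taking $N$ large and then $\eps$ small gives \eqref{lyap}.
\end{proof}

\section{Feedback stabilization and mixing}\label{sec:feedback}

\subsection{Tracking a weak solution}

Let $\cU$ be the space of divergence-free fields in $L^2(0,1;L^2)$. Fix a sequence $(\alpha_l)_{l\geq1}$ in $L^\infty(0,1)$ whose span is dense in $L^1(0,1)$. The fields $e_k=\nabla^\perp(\sin k_1x_1\,\sin k_2x_2)$, with $k_1,k_2\geq1$, form an orthogonal basis of the divergence-free fields. We set
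\[
\cU_{N,M}=\operatorname{span}\{\alpha_l(t)e_k(x)\ :\ |k|\leq N,\ l\leq M\}.
\]
Given a weak solution and an initial state $Y\in\cK_\eps$ for the reference solution, we apply to the latter the additional force
\begin{equation}\label{control}
h(t)=\alpha(t)\,b(0),\qquad t\in(0,1),
\end{equation}
where $\alpha\in\operatorname{span}(\alpha_1,\dots,\alpha_M)$ is to be chosen. This control belongs to $\cU_{N,M}$. It depends only on the two states at time $0$, and not on $f$.

\begin{theorem}\label{thm:stab}
There exist $N$, $M$, $\alpha$, constants $\eps_0,R_*,\theta\in(0,1)$ and $C_*>0$, depending only on $\nu,\lambda,\gamma,B$ and $(\alpha_l)$, such that the following holds for $\eps\leq\eps_0$. If $\cR(0)\leq R_*$, then $f+h$ is admissible on $(0,1)$, and the reference solution issued from $Y$ with this force satisfies
\[
\cR(1)\leq\theta\,\cR(0),\qquad\|h\|_{\cU}\leq C_*\cR(0)^{1/2}.
\]
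\end{theorem}

\begin{proof}
The parameters are chosen in the following order: $N$, then $\alpha$ and $M$, then $\eps_0$ and $R_*$. Write $\cR_0=\cR(0)$ and $\beta(t)=1-\int_0^t\alpha$. Approximating $\tau^{-1}\mathbf 1_{(0,\tau)}$ in $L^1$, with $\tau$ small, we can find $M$ and $\alpha$ such that
\[
\|\alpha\|_{L^1}\leq2,\qquad|\beta(1)|\leq\tfrac12,
\]
and such that $\|\beta\|_{L^2}$ is as small as we wish in terms of $N$. Since $\|b(0)\|\leq2\cR_0^{1/2}$, the bound on $h$ holds, and $f+h$ is admissible for small $R_*$.

\emph{Step 1: a rough bound.} As long as $\cR\leq1$, \eqref{crude} and \eqref{modes} give $\cR'+\frac12D\leq C\cR+2|\alpha|(\cR+\cR_0)$. For small $R_*$, we deduce that $\cR\leq1$ on $[0,1]$ and
\begin{equation}\label{rough}
\sup_{[0,1]}\cR+\int_0^1D\leq C\cR_0 .
\end{equation}
In particular, the results of Section~\ref{sec:reduction} apply on $[0,1]$.

\emph{Step 2: the controlled modes.} Let $\chi=\eps\cB\nabla\Delta^{-1}d$, which is $O_N(\eps\cR^{1/2})$. By \eqref{model1} and the bound on $\eps\partial_tU$ in \eqref{ref},
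\[
\chi'=-\cB q+O_N(\eps^{1/4}\cR^{1/2}).
\]
Hence $\tilde b=b-\chi-\beta b(0)$ satisfies $\tilde b(0)=O_N(\eps\cR_0^{1/2})$ and, by \eqref{model3},
\begin{gather*}
\tilde b'=\nu\Delta\tilde b-\cB(\tilde b+\zeta)+F,\\
F=O_N\big(\eps^{1/4}\Sigma^{1/2}+\cR+(\eps|\alpha|+|\beta|)\cR_0^{1/2}\big).
\end{gather*}
We have $|\langle\cB\varphi,\tilde b\rangle|\leq C\|\varphi\|\,\|\nabla\tilde b\|$ with $C$ independent of $N$. Therefore
\[
(\|\tilde b\|^2)'\leq C\|\tilde b\|^2+C\|\zeta\|^2+2\|F\|\,\|\tilde b\| .
\]
Gr\"onwall's lemma, \eqref{modes} and \eqref{rough} give
\[
\sup_{[0,1]}\|\tilde b\|\leq\Big(CN^{-1}+C_N\big(\eps^{1/4}+R_*^{1/2}+\|\beta\|_{L^2}\big)\Big)\cR_0^{1/2}.
\]
We choose $\alpha$, $\eps_0$ and $R_*$ in terms of $N$ so that $\|\beta\|_{L^2}\leq N^{-1}$ and
\begin{equation}\label{bclose}
\sup_{[0,1]}\|b-\beta b(0)\|\leq CN^{-1}\cR_0^{1/2}.
\end{equation}

\emph{Step 3: contraction.} We may assume that $C_N\eps\leq N^{-1}$ in Lemma~\ref{lem:lyap}. Inserting \eqref{bclose} into \eqref{lyap} and using $(\beta^2)'=-2\alpha\beta$, we obtain
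\[
\cL'+c_1\cL\leq\tfrac12(\beta^2)'\|b(0)\|^2+C\big(\beta^2+N^{-1}(1+|\alpha|)\big)\cR_0 .
\]
An integration by parts gives $\int_0^1e^{c_1t}(\beta^2)'\,\mathrm dt\leq e^{c_1}\beta(1)^2-1\leq0$. Consequently,
\[
e^{c_1}(1-N^{-1})\cR(1)\leq e^{c_1}\cL(1)\leq(1+CN^{-1})\cR_0 .
\]
Since $c_1$ and $C$ do not depend on $N$, the claim holds with $\theta=e^{-c_1/2}$ for $N$ large.
\end{proof}

\subsection{Exponential mixing}

Let $\ell$ be the law of $\eta_n$ on $\cU$. A \emph{random weak solution} is a process, defined on a probability space with a filtration $(\cF_n)_{n\in\mathbb N}$, such that:
\begin{itemize}
\item $\eta_n$ is $\cF_{n+1}$-measurable and independent of $\cF_n$;
\item almost every path is a weak solution with the force \eqref{force};
\item $X_n=(\rho,m,E)(n)$ is $\cF_n$-measurable.
\end{itemize}
No Markov property is required. Since the force is periodic in law, we call the solution \emph{stationary} if the law of $X_n$ does not depend on $n$.

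The state space is $\cX=L^1\times L^1\times\mathbb R$, with the norm $\eps^{-1}\|\rho\|_{L^1}+\|m\|_{L^1}+|E|$. We regard $\cK_\eps$ as a compact subset of $\cX$ through $(r,U)\mapsto(r,rU,\cE(r,rU))$. We denote by $\|\cdot\|_*$ the norm on measures that is dual to the norm of bounded Lipschitz functions. The following theorem is our main result.

\begin{theorem}\label{thm:main}
Let $\nu>0$, $\lambda\geq0$, $\gamma>1$ and $B>0$ be arbitrary, and let $N,M,\eps_0$ be given by Theorem~\ref{thm:stab}. Assume that:
\begin{itemize}
\item[\rm(F1)] $\|\eta\|_{L^\infty(0,1;H^3)}\leq B$ for $\ell$-almost every $\eta$;
\item[\rm(F2)] $0$ belongs to the support of $\ell$;
\item[\rm(F3)] there is $C_\ell$ such that, for all $h\in\cU_{N,M}$, the total variation distance between $\ell$ and its translate by $h$ is at most $C_\ell\|h\|_{\cU}$.
\end{itemize}
Then there exist $C,c>0$, independent of $\eps$, and for every $\eps\in(0,\eps_0]$ a probability measure $\mu_\eps$ on $\cK_\eps$, with the following properties.
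\begin{enumerate}
\item For $R\geq1$, every random weak solution with $E(0)\leq R$ satisfies
\begin{equation}\label{mixing}
\|\operatorname{Law}(X_n)-\mu_\eps\|_*\leq C\exp\big(CR^{1/\gamma}-cn\big),\qquad n\in\mathbb N .
\end{equation}
\item For every random weak solution and every continuous $\varphi:\cX\to\mathbb R$,
\[
\frac1n\sum_{j=0}^{n-1}\varphi(X_j)\longrightarrow\int_{\cX}\varphi\,\mathrm d\mu_\eps\qquad\text{almost surely.}
\]
\item A stationary random weak solution exists. Every such solution has $\operatorname{Law}(X_n)=\mu_\eps$, and almost all of its paths are reference solutions.
\end{enumerate}
\end{theorem}

\begin{proof}
In this proof, constants may also depend on $\ell$ and $(\alpha_l)$. By Lemma~\ref{lem:K}, the relation $Y_{n+1}=S(Y_n,\eta_n)$ defines a Feller chain on the compact set $\cK_\eps$. It has an invariant measure $\mu_\eps$ by the Krylov--Bogolyubov theorem. This provides a stationary solution.

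Let $X$ be a random weak solution with $E(0)\leq R$. By Lemma~\ref{lem:absorb}, there is a deterministic integer $n_0\leq CR^{1/\gamma}$ such that $E\leq R_0$ from time $n_0$ on. We will construct a stationary copy $Y$ of the chain that approaches $X$. We write $\cR_n$ for the relative energy of $X_n$ with respect to $Y_n$.

\emph{Step 1: comparison of $\cR$ with norms and energies.} We have $m-rU=z+\delta U$ and
\begin{equation}\label{threepoint}
H(\rho|1)=H(\rho|r)+H(r|1)+(H'(r)-H'(1))\delta .
\end{equation}
Hence
\[
E-\cE(r,rU)=\cR+\int z\cdot U+\frac12\int\delta|U|^2+\eps^{-2}\int(H'(r)-H'(1))\delta .
\]
By \eqref{ref} and \eqref{delta}, it follows that
\begin{equation}\label{dist}
\cR_n\leq1\quad\Longrightarrow\quad\|X_n-Y_n\|_{\cX}\leq C\cR_n^{1/2}.
\end{equation}
In the other direction, if $E\leq1$, then $\|\delta\|_{L^1}\leq C\eps(E^{1/2}+\|a\|_{L^\infty})$, and \eqref{threepoint} gives $\cR\leq C(E+\|(a,U)\|_{L^\infty}^2)$. Interpolating between $L^2$ and $H^4$, we get
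\begin{equation}\label{bothsmall}
\cR\leq CE+C\cE(r,rU)^{3/4}.
\end{equation}

Fix $R_1\in(0,R_*]$ such that $C_\ell C_*\sum_{j\geq0}(\theta^jR_1)^{1/2}\leq\frac12$. By (F1), (F2) and interpolation, $\int_0^1\|\eta_n\|_{L^\infty}^2$ is arbitrarily small with positive probability. In view of \eqref{smallforce} and \eqref{bothsmall}, there exist $n_1\geq1$ and $p_0>0$, independent of $\eps$, with the following property. If $n\geq n_0$ and the two solutions are driven by the same force on $[n,n+n_1)$, then $\cR_{n+n_1}\leq R_1$ with conditional probability at least $p_0$.

\emph{Step 2: the coupling.} We enlarge the probability space by adding $Y_0$, with law $\mu_\eps$, and uniform random variables $\upsilon_n$. These are independent of each other and of the original space. Let $\cF_n'$ be generated by $\cF_n$, $Y_0$ and $\upsilon_0,\dots,\upsilon_{n-1}$. The variable $\eta_n$ is still independent of $\cF'_n$.

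Let $h_n\in\cU_{N,M}$ be $\cF_n'$-measurable. Maximal couplings can be chosen measurably with respect to a parameter \cite[Ch.~1]{KS}. Disintegrating such a coupling with respect to its first component, we obtain a measurable function $\eta_n'$ of $(h_n,\eta_n,\upsilon_n)$ such that
\begin{equation}\label{maxcoupling}
\operatorname{Law}(\eta_n'\mid\cF_n')=\ell,\qquad\mathbb P(\eta_n'\neq\eta_n+h_n\mid\cF_n')\leq C_\ell\|h_n\|_{\cU}.
\end{equation}
Set $Y_{n+1}=S(Y_n,\eta_n')$. Whatever the choice of the $h_n$, the process $Y$ is a stationary copy of the chain.

We take $h_n=0$ for $n<n_0$, and then run successive trials. A trial begins with $n_1$ steps in which $h_n=0$. If the relative energy then exceeds $R_1$, the trial fails. Otherwise it enters a second phase, in which $h_n$ is the feedback \eqref{control} computed from $(X_n,Y_n)$. In this phase, the trial fails at the end of the first step with $\eta_n'\neq\eta_n+h_n$. Each failure starts a new trial.

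\emph{Step 3: the time of success.} After $j$ successful steps of the second phase, the relative energy is at most $\theta^jR_1$, by Theorem~\ref{thm:stab}. By \eqref{maxcoupling}, the next step fails with conditional probability at most $C_\ell C_*(\theta^jR_1)^{1/2}$. Let $T$ be the duration of a trial, with $T=\infty$ if it never fails. Conditionally on the past at the start of the trial,
\[
\mathbb P(T<\infty)\leq1-\tfrac12p_0,\qquad\mathbb P(T=n_1+j+1)\leq\theta^{j/2},\quad j\geq0 .
\]
Hence, for small $c>0$, the conditional expectation of $e^{cT}\mathbf 1_{\{T<\infty\}}$ is at most $1-\frac14p_0$. Almost surely, some trial never fails. Let $\tau$ be the time at which its second phase begins. Summing over the number of failed trials gives
\[
\mathbb E\,e^{c(\tau-n_0)}\leq e^{cn_1}\sum_{i\geq0}(1-\tfrac14p_0)^i\leq C .
\]
For $n\geq\tau$ we have $\cR_n\leq\theta^{n-\tau}$. By \eqref{dist}, after decreasing $c$,
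\begin{equation}\label{pathwise}
\min\big(1,\|X_n-Y_n\|_{\cX}\big)\leq Ce^{-c(n-\tau)},\qquad n\in\mathbb N .
\end{equation}
Taking expectations proves \eqref{mixing}.

\emph{Step 4: uniqueness and time averages.} Any random weak solution remains one after conditioning on the event $\{E(0)\leq R\}\in\cF_0$. Letting $R\to\infty$, we see that $\operatorname{Law}(X_n)\to\mu_\eps$ in all cases. A stationary solution thus has law $\mu_\eps$, so that $X_0\in\cK_\eps$ almost surely. By weak-strong uniqueness, its paths are reference solutions. This proves the third item.

In particular, $\mu_\eps$ is the only invariant measure of the chain on $\cK_\eps$. Hence $Y$ is ergodic, and Birkhoff's theorem applies to $\varphi(Y_n)$. Since $\cK_\eps$ is compact, \eqref{pathwise} implies $\varphi(X_n)-\varphi(Y_n)\to0$ almost surely. This proves the second item when $E(0)$ is bounded. The general case follows by conditioning.
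\end{proof}

\section{Extension to the incompressible limit}\label{sec:limit}

The constants in \eqref{mixing} do not depend on $\eps$, so we can compare $\mu_\eps$ with the statistics of the incompressible system
\begin{equation}\label{INS}
\partial_tv+\PP(v\cdot\nabla v)=\nu\Delta v+f,\qquad\dv v=0 .
\end{equation}
Let $\hat\mu_\eps$ be the law of the momentum under $\mu_\eps$, viewed as a measure on $L^1$.

\begin{theorem}\label{thm:limit}
Under the assumptions of Theorem~\ref{thm:main}, there exist a stationary measure $\mu_0$ of \eqref{INS} and constants $C,\varsigma>0$ such that $\|\hat\mu_\eps-\mu_0\|_*\leq C\eps^{\varsigma}$ for all $\eps\leq\eps_0$. Moreover, $\|\rho-1\|\leq C\eps^2$ on the support of $\mu_\eps$.
\end{theorem}

\begin{proof}
The last claim follows from \eqref{refbounds}. Let $(r,U)$ and $v$ be the solutions of \eqref{NS} and \eqref{INS} issued from rest, with the same force. Then $V$ solves \eqref{INS} with the additional source
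\[
\PP\big((r^{-1}-1)LU-V\cdot\nabla Q-Q\cdot\nabla V\big),
\]
whose $H^{-1}$ norm is at most $C\eps$ by \eqref{refbounds}. Since $\nabla V$ is bounded, the energy estimate for $V-v$ gives $\|(V-v)(t)\|\leq C\eps e^{Ct}$. Also $\|rU-V\|\leq C\eps$. Together with \eqref{mixing}, this yields
\begin{equation}\label{twolimits}
\|\operatorname{Law}(v(n))-\hat\mu_\eps\|_*\leq C(\eps e^{Cn}+e^{-cn}).
\end{equation}
We apply \eqref{twolimits} at two times $n<n'$ and let $\eps\to0$. This shows that $\operatorname{Law}(v(n))$ is a Cauchy sequence, within $Ce^{-cn}$ of its limit $\mu_0$. The fields $v(n)$ are bounded in $H^4$, as limits of $V(n)$, so the laws also converge weakly on $L^2$. The time-one map of \eqref{INS} is continuous in $L^2$, hence $\mu_0$ is stationary. It remains to take for $n$ the integer part of $|\log\eps|/(C+c)$ in \eqref{twolimits}.
\end{proof}

\section{Illustration}\label{sec:example}

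Take $\alpha_l(t)=\cos((l-1)\pi t)$ and
\[
\eta_n(t,x)=\sum_{k,l}A_{kl}\,\xi^n_{kl}\,\alpha_l(t)e_k(x),\qquad\sum_{k,l}|A_{kl}|\,\|e_k\|_3\leq B,
\]
where the $\xi_{kl}^n$ are independent and uniformly distributed on $[-1,1]$. Conditions (F1) and (F2) hold because the series converges absolutely. Translating a uniform variable on $[-1,1]$ by $s$ changes its law by at most $|s|/2$ in total variation. Hence (F3) holds as soon as $A_{kl}\neq0$ for $|k|\leq N$ and $l\leq M$. These coefficients may be arbitrarily small, and all the others may vanish. Theorem~\ref{thm:main} thus covers a strong random stirring of one large-scale vortex, together with a faint finite-dimensional noise. No acoustic mode is forced.

\section{Conclusion}\label{sec:conclusion}

At low Mach number and arbitrary Reynolds number, all finite-energy weak solutions of the randomly forced system \eqref{NS} have the same long-time statistics. A possible failure of uniqueness or of regularity has no effect on these statistics, because every weak solution can be tracked by a regular one through a feedback on finitely many parabolic modes.

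Three restrictions are used in an essential way. The boundedness of the force and the smallness of $\eps$ provide the regular trajectories of Lemma~\ref{lem:smooth}; with white noise, rare large excursions would leave this class. Dimension two enters through the vorticity estimate and through \eqref{sobolev}. Removing any of these restrictions appears to require progress on global regularity.

Two other questions seem more accessible. The first is to force a set of spatial modes that does not depend on the viscosity, as in \cite{HM,KNS}. The second is to treat general domains with no-slip walls, where acoustic boundary layers appear.

\appendix
\section{Justification of the identity \eqref{Jid}}

Let $\vartheta=\rho/(1+\rho)$. By truncation and dominated convergence, the renormalized equation holds for this function of $\rho$. Thus, in the sense of distributions,
\[
\partial_t\vartheta+u\cdot\nabla\vartheta=-\vartheta(1-\vartheta)\dv u,\qquad\partial_tr+u\cdot\nabla r=-r\dv U+w\cdot\nabla r .
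\]
Both functions are bounded and $u\in L^2_{\rm loc}H^1$. By the commutator lemma of DiPerna and Lions \cite{DL}, the chain rule applies to smooth functions of $(\vartheta,r)$. For
\[
\sigma=\frac{\vartheta-r(1-\vartheta)}{\vartheta+r(1-\vartheta)},
\]
it gives
\[
\partial_t\sigma=-\dv(\sigma u)+\sigma\dv u-\frac{1-\sigma^2}{2r}\dv(rw).
\]
Applying $\nabla\Delta^{-1}$, we find $\partial_t\psi+u\cdot\nabla\psi=\Psi_1+\Psi_2$, and $\partial_t\psi\in L^2_{\rm loc}L^s$ for every $s<\infty$.

We now test \eqref{diff2} with spatial mollifications of $\psi$. For $1<s<\gamma$, we have $z\in L^2_{\rm loc}L^s$ and $z\otimes u\in L^1_{\rm loc}L^s$. Hence the terms containing $\partial_t\psi$ and $\nabla\psi$ pass to the limit. The pressure term does so by dominated convergence, since $\dv\psi=\sigma-\bar\sigma$ is bounded and $p(\rho)$ is integrable. The viscous term tends to $-(\nu+\lambda)\int\sigma\dv w$, because $\psi$ is a gradient. Finally, $\psi$ is continuous in time with values in $C(\mathbb T^2)$ and $z$ is weakly continuous. Therefore $\cJ$ is continuous, and \eqref{Jid} holds in integrated form between any two times.

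\begin{thebibliography}{99}

\bibitem{BFH} D.~Breit, E.~Feireisl, and M.~Hofmanov\'a, ``On the long-time behavior of compressible fluid flows excited by random forcing,'' \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, vol.~41, pp. 961--993, 2024.

\bibitem{BFHM} D.~Breit, E.~Feireisl, M.~Hofmanov\'a, and B.~Maslowski, ``Stationary solutions to the compressible Navier--Stokes system driven by stochastic forces,'' \emph{Probab. Theory Related Fields}, vol.~174, 2019.

\bibitem{CCY} G.-Q.~G. Chen, M.~Coti Zelati, and C.~C. Yeung, ``Vanishing Mach number limit of stochastic compressible flows,'' arXiv:2311.14660, 2023.

\bibitem{CXZ} Y.~Chen, S.~Xiang, and Z.~Zhang, ``Exponential mixing for nonlinear Schr\"odinger equations perturbed by bounded degenerate noise,'' arXiv:2604.05911, 2026.

\bibitem{CGT} M.~Coti Zelati, N.~Glatt-Holtz, and K.~Trivisa, ``Invariant measures for the stochastic one-dimensional compressible Navier--Stokes equations,'' \emph{Appl. Math. Optim.}, vol.~83, pp. 1487--1522, 2021.

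\bibitem{Danchin} R.~Danchin, ``Zero Mach number limit for compressible flows with periodic boundary conditions,'' \emph{Amer. J. Math.}, vol.~124, 2002.

\bibitem{DL} R.~J. DiPerna and P.-L. Lions, ``Ordinary differential equations, transport theory and Sobolev spaces,'' \emph{Invent. Math.}, vol.~98, 1989.

\bibitem{DPS} D.~Donatelli, L.~Pescatore, and S.~Spirito, ``Invariant measures for the one-dimensional stochastic Navier--Stokes--Korteweg equations,'' arXiv:2606.07423, 2026.

\bibitem{FFH} F.~Fanelli, E.~Feireisl, and M.~Hofmanov\'a, ``Ergodic theory for energetically open compressible fluid flows,'' \emph{Physica D}, vol.~423, 2021.

\bibitem{Feireisl} E.~Feireisl, \emph{Dynamics of Viscous Compressible Fluids}. Oxford University Press, 2004.

\bibitem{FJN} E.~Feireisl, B.~J. Jin, and A.~Novotn\'y, ``Relative entropies, suitable weak solutions, and weak-strong uniqueness for the compressible Navier--Stokes system,'' \emph{J. Math. Fluid Mech.}, vol.~14, 2012.

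\bibitem{FeP} E.~Feireisl and H.~Petzeltov\'a, ``Bounded absorbing sets for the Navier--Stokes equations of compressible fluid,'' \emph{Comm. Partial Differential Equations}, vol.~26, 2001.

\bibitem{FP} C.~Foias and G.~Prodi, ``Sur le comportement global des solutions non stationnaires des \'equations de Navier--Stokes en dimension 2,'' \emph{Rend. Sem. Mat. Univ. Padova}, vol.~39, 1967.

\bibitem{HL} T.~Hagstrom and J.~Lorenz, ``All-time existence of classical solutions for slightly compressible flows,'' \emph{SIAM J. Math. Anal.}, vol.~29, 1998.

\bibitem{HM} M.~Hairer and J.~C. Mattingly, ``Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing,'' \emph{Ann. of Math.}, vol.~164, 2006.

\bibitem{KNS} S.~Kuksin, V.~Nersesyan, and A.~Shirikyan, ``Exponential mixing for a class of dissipative PDEs with bounded degenerate noise,'' \emph{Geom. Funct. Anal.}, vol.~30, 2020.

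\bibitem{KS} S.~Kuksin and A.~Shirikyan, \emph{Mathematics of Two-Dimensional Turbulence}. Cambridge University Press, 2012.

\bibitem{LPT} H.~Lhachemi, C.~Prieur, and E.~Tr\'elat, ``Stabilization of a wave-heat cascade system,'' arXiv:2601.16610, 2026.

\bibitem{Lions} P.-L. Lions, \emph{Mathematical Topics in Fluid Mechanics, Vol.~2: Compressible Models}. Oxford University Press, 1998.

\bibitem{LM} P.-L. Lions and N.~Masmoudi, ``Une approche locale de la limite incompressible,'' \emph{C. R. Acad. Sci. Paris S\'er. I}, vol.~329, 1999.

\bibitem{LiuLu} R.~Liu and K.~Lu, ``Spectral gap for the three-dimensional damped cubic wave equation with degenerate noise,'' arXiv:2608.28459, 2026.

\bibitem{LWXZZ} Z.~Liu, D.~Wei, S.~Xiang, Z.~Zhang, and J.-C. Zhao, ``Exponential mixing for random nonlinear wave equations: weak dissipation and localized control,'' arXiv:2407.15058, 2024.

\bibitem{MN} A.~Matsumura and T.~Nishida, ``The initial value problem for the equations of motion of viscous and heat-conductive gases,'' \emph{J. Math. Kyoto Univ.}, vol.~20, 1980.

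\bibitem{PSW} Y.~Peng, X.~Shi, and Y.~Wu, ``Exponential decay for Lions--Feireisl's weak solutions to the barotropic compressible Navier--Stokes equations in 3D bounded domains,'' \emph{Indiana Univ. Math. J.}, vol.~70, 2021.

\bibitem{Shi} A.~Shirikyan, ``Control and mixing for 2D Navier--Stokes equations with space-time localised noise,'' \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, vol.~48, 2015.

\bibitem{VH} A.~I. Vol'pert and S.~I. Hudjaev, ``On the Cauchy problem for composite systems of nonlinear differential equations,'' \emph{Math. USSR-Sb.}, vol.~16, 1972.

\end{thebibliography}

\end{document}
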